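\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\KK}{\mathscr{K}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\avg}{\operatorname{avg}_{\chi}}

\begin{document}

\title{Mordell-Weil ranks of the predicted size\\ over Hilbert class fields of CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A$ be a modular abelian variety of $\mathrm{GL}_2$-type over a totally real field $F$. Let $K$ run over CM extensions of $F$ with root number $-1$, and let $h$ be the number of anticyclotomic class group characters of $K$. Root numbers predict $h\dim A$ independent points over the Hilbert class field of $K$. We prove that, on average over $K$, at most $Ch$ of them are missing, provided the Hecke field has no abelian subfield other than $\Q$. Here $C$ is an absolute constant. For every $A$, we show that the rank is $h^{1+o(1)}$ for almost all $K$.
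\end{abstract}

\section{Introduction and statement of results}

Let $A$ be a modular abelian variety of $\mathrm{GL}_2$-type over a totally real field $F$. For a CM extension $K/F$, write $H_K$ for its Hilbert class field and $D_K$ for the norm of its relative discriminant. Let $\CC(K)$ be the group of class group characters of $K$ which are trivial on the ideals of $F$. It has order $D_K^{1/2+o(1)}$, and it contains all class group characters when $F$ has class number one. When the root number is $-1$, the Birch and Swinnerton-Dyer conjecture predicts that
\begin{equation}\label{pred}
\rank A(H_K)\geq\dim A\cdot|\CC(K)|,
\end{equation}
and one expects asymptotic equality. The results in the literature are much weaker.
\begin{itemize}
\item For elliptic curves over $\Q$, the problem was taken up by Michel and Venkatesh [MV]. Templier [Te1], [Te2] proved that the rank is $\gg D_K^{\delta}$ for a small $\delta>0$.
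\item Hansen [Ha] extended Templier's bound to $\mathrm{GL}_2$-type abelian varieties over totally real fields of class number one. For general $F$, Burungale and Tian [BT] showed geometrically that the number of nontrivial twisted Heegner points tends to infinity.
\end{itemize}
The analytic proofs divide a first moment by a subconvex bound (see [HY] for recent explicit bounds). That method would need the Lindel\"of hypothesis to reach even the exponent $\frac12$ in (\ref{pred}). We obtain this exponent for almost all $K$. On average over $K$ we also obtain the constant $\dim A$, up to a bounded defect.

We need some notation. A \emph{newform} is a cuspidal holomorphic Hilbert newform over $F$ with even weights and trivial central character; it may have CM. A \emph{family} $\KK$ is a nonempty set of CM extensions of $F$ defined by conditions on the completions at finitely many places. We always require its members to be unramified at the primes dividing the conductors of the newforms in question. Put
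\[
\Av_{\KK}u=\limsup_{X\to\infty}\frac{\sum_{K\in\KK,\,D_K\leq X}u(K)}{\#\{K\in\KK:D_K\leq X\}}.
\]
For $\chi\in\CC(K)$ with theta series $\theta_\chi$, the root number of $L(s,f\otimes\theta_\chi)$ is $(-1)^e$, where $e\in\{0,1\}$ does not depend on $\chi$. We say that this L-function has an \emph{extra zero} if its order at $s=\frac12$ exceeds $e$.

\medskip
\textbf{Theorem 1.1.} \emph{There is an absolute constant $C$ with the following property. Let $f_1,\dots,f_r$ be distinct newforms over a totally real field $F$, and let $\KK$ be a family. Let $\beta(K)$ be the proportion of $\chi\in\CC(K)$ for which all $r$ functions $L(s,f_i\otimes\theta_\chi)$ have an extra zero. Then for every $B>0$,
\[
\Av_{\KK}\min\Big(\frac{\beta}{1-\beta},\,B\Big)\leq\frac Cr .
\]
In particular $\Av_{\KK}\beta\leq C/r$.}

\medskip
The case $r=1$ gives a positive proportion of twists with no extra zero. We gain much more by taking the $f_i$ to be Galois conjugates of one form.

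\medskip
\textbf{Corollary 1.2.} \emph{Let $f$ have parallel weight two and Hecke field $E$, and let $E_0$ be the largest subfield of $E$ abelian over $\Q$. For either root number, the proportion $\beta(K)$ of $\chi$ for which $L(s,f\otimes\theta_\chi)$ has an extra zero satisfies $\Av_\KK\beta\leq C/[E:E_0]$.}

\medskip
Let $A/F$ be an abelian variety attached to such an $f$. Thus $\dim A=[E:\Q]$, the field $E$ acts on $A$ up to isogeny, and the factor of $L(s,A)$ belonging to $\iota:E\to\C$ is $L(s-\frac12,f^\iota)$.

\medskip
\textbf{Corollary 1.3.} \emph{Suppose the root number is $-1$ throughout $\KK$.}
\begin{enumerate}
\item[(i)] \emph{We have}
\[
\Av_{\KK}\max\Big(0,\ \dim A-\frac{\rank A(H_K)}{|\CC(K)|}\Big)\leq C\,[E_0:\Q].
\]
\item[(ii)] \emph{The proportion of $\chi\in\CC(K)$ which do not occur in $A(H_K)\otimes\C$ is at most $C/\dim A$ on average.}
\item[(iii)] \emph{For $0<t\leq\frac12$, the fields with $\rank A(H_K)<t\,|\CC(K)|$ have upper density at most $2Ct$ in $\KK$. Along a subset of $\KK$ of density one,}
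\[
\rank A(H_K)=D_K^{\frac12+o(1)}.
\]
\end{enumerate}

If $E$ has degree $n\geq3$ and Galois group $S_n$, then $E_0=\Q$, and (i) supplies a proportion $1-C/n$ of the rank predicted by (\ref{pred}). Every totally real $E$ occurs for a suitable $F$: one takes a sufficiently general totally real point on a Hilbert modular variety [MB] and applies potential modularity [BLGGT]. Since $C$ does not depend on $F$, proportions arbitrarily close to one do occur.

These results fall short of (\ref{pred}) in two ways. They say nothing about an individual $K$, and for an elliptic curve the proportion they give is positive but not close to one.

Here is an outline of the proof. We attach to each $f_i$ a mollified central value or derivative $W_i(K,\chi)$. We show that the $W_i$ have mean one and are almost uncorrelated, so that their average is rarely zero. For $D_K\approx X$, the $W_i$ are Dirichlet polynomials a little longer than $X$, and the off-diagonal terms in their second moment are not negligible. We bound these terms without evaluating them.

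The pairs consisting of a field $K$ and an ideal class index the Fourier coefficients of automorphic functions on $\mathrm{PGSp}_4$. Coefficients of Klingen Eisenstein series are Rankin-Selberg L-values, as B\"ocherer [Bo] showed in the holomorphic case. So Parseval's identity bounds our second moment by the mean square of a wave packet of Klingen Eisenstein series over an expanding horosphere. For the short part of $W_i$, the terms of this series have essentially disjoint supports. For the part of length near $X$, we use equidistribution of the horosphere and unitarity of the intertwining operator. In both cases the mean square is at most twice its diagonal part, up to a negligible error, and the diagonal part is computed by an Euler product.

Several of the tools are borrowed. Averaging over both $K$ and $\chi$ appears in Fouvry and Iwaniec [FI]. Our mollifier is of the kind used in [KMV], and we evaluate it by the Fourier method of [GT, Appendix D]. Galois conjugation of the character is central to the work of Rohrlich [Ro] and Chinta [Ch]. It is of little use here, because too little is known about the structure of class groups. Conjugation of the form is familiar from applications of Maeda's conjecture, such as [CC].

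Section two collects what we need about Hilbert modular forms and $\mathrm{PGSp}_4$. Section three deduces the results above from Proposition 3.1, and section four proves that proposition.

\section{Background and lemmas}

Write $d=[F:\Q]$ and $\A$ for the adeles of $F$. At a finite place $v$ we use the usual notation $\OO_v$, $\varpi$, $q=q_v$. Let $\psi$ be the standard character of $\A/F$; additive measures are self-dual. For a group $H$ we put $[H]=H(F)\backslash H(\A)$, with its invariant probability measure. Implied constants may depend on all fixed data unless they are called absolute. Constants in exponents are always absolute.

\subsection{Hilbert modular forms}

Let $f$ be a newform of weights $(k_v)$ and conductor $\mathfrak n$, generating the representation $\pi$. It is tempered [Bl], so its normalized Hecke eigenvalues are real and satisfy $|\lambda(v)|\leq2$. Put
\[
\gamma(s)=\prod_{v\mid\infty}(2\pi)^{-2s}\frac{\Gamma(s+k_v/2)^2}{\Gamma(k_v/2)^2},\qquad Q_K=\N\mathfrak n\cdot\mathrm{disc}(F)^2D_K .
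\]
Then $Q_K^s\gamma(s)L(\frac12+s,f\otimes\theta_\chi)$ is entire. It is even or odd according to the sign $(-1)^e=(-1)^d\eta_K(\mathfrak n)$, where $\eta_K$ is the quadratic character of $K/F$; see [CV].

The function $L(s,\Ad\,\pi)$ is entire [GJ] and has no zeros in $\mathrm{Re}\,s\geq1$. Both functions grow polynomially in vertical strips. The function $L(s,\pi\times\pi')$ has a simple pole at $s=1$ if $\pi=\pi'$, and is finite and nonzero there otherwise. A superscript $S$ denotes removal of the Euler factors in $S$, and a subscript $S$ denotes their product. We also use that a family has $\sim c_{\KK}X$ members with $D_K\leq X$, where $c_{\KK}>0$ ([DW], [Wo]).

\medskip
\textbf{Lemma 2.1.} \emph{Let $f$ have parallel weight two.}
\begin{enumerate}
\item[(a)] \emph{The presence of an extra zero is invariant under $(f,\chi)\mapsto(f^\sigma,\chi^\sigma)$, for $\sigma\in\mathrm{Aut}(\C)$.}
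\item[(b)] \emph{If $e=1$ and $L(s,f^\iota\otimes\theta_\chi)$ has no extra zero, then $\chi$ occurs in $A(H_K)\otimes_{E,\iota}\C$.}
\end{enumerate}

\emph{Proof.} We use [YZZ, Theorems 1.2--1.4]. The quaternion algebra in those theorems depends only on $K$ and $\mathfrak n$ in our situation. If $e=0$, Waldspurger's formula says that the central value is nonzero exactly when some vector in the transfer of $\pi$ to a totally definite algebra has nonzero $\chi$-period. This period is a finite sum, to which we can apply $\sigma$. If $e=1$, the Gross-Zagier formula and the positivity of the height say that the central derivative is nonzero exactly when some Heegner point has nonzero $(f,\chi)$-component. This condition is also preserved by $\sigma$, and the component is defined over $H_K$. $\square$

\subsection{The group $\mathrm{PGSp}_4$}

Let $G=\mathrm{PGSp}_4$, with similitude $\nu$. Matrices act on row vectors, with basis $e_1,\dots,e_4$ and $\langle e_1,e_3\rangle=\langle e_2,e_4\rangle=1$. The Siegel parabolic $P=NM$ consists of the products of
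\[
n(U)=\begin{pmatrix}1&U\\0&1\end{pmatrix},\quad U={}^tU,\qquad m(Z,\nu)=\begin{pmatrix}Z&0\\0&\nu\,{}^tZ^{-1}\end{pmatrix}.
\]
Put $\Delta(n\,m(Z,\nu))=|\det Z/\nu|^2$. Our horosphere is
\[
\PP_X=P(F)\backslash\{p\in P(\A):\Delta(p)=1/X\},
\]
with its invariant probability measure.

Let $Q$ be the Klingen parabolic fixing the line through $e_2$. For $g\in Q$, let $h(g)\in\mathrm{GL}_2$ be its action on $e_2^\perp/\langle e_2\rangle$ in the basis $e_1,e_3$. Let $P_0,N_0,M_0$ be the intersections of $P,N,M$ with $Q$. Thus $N_0$ is given by $U_{12}=U_{22}=0$, and $M_0$ by $Z$ being upper triangular.

For $m_0\in M_0$ put $y_j=Z_{jj}^2/\nu$. Then $\Delta(m_0)=|y_1y_2|$, and $h(m_0)$ is $\mathrm{diag}(y_1,1)$ up to a scalar. Let $\mathbf K$ and $\mathbf K_M$ be the standard maximal compact subgroups of $G(\A)$ and $M(\A)$. Define $Y(nm_0k)=|y_1|$ for $k\in\mathbf K_M$.

Let $\|x\|=\prod_v\|x\|_v$, with Euclidean norms at the real places and sup norms elsewhere. Define two functions on $Q(F)\backslash G(\A)$ by
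\[
\rho(g)=\frac{\|e_2g\|^2}{|\nu(g)|},\qquad
\tau(g)=\frac1{|\nu(g)|}\min_{0\neq x\in Fe_1+Fe_3}\ \prod_v\min_{t\in F_v}\|(x+te_2)g\|_v^2 .
\]
They are right $\mathbf K$-invariant. For $g\in Q(\A)$, the number $\tau(g)$ is the minimum of $\|xh(g)\|^2/|\det h(g)|$ over nonzero $x\in F^2$. So $\tau\ll1$ by Minkowski's theorem, and a cusp form evaluated at $h(g)$ is $O_B(\tau(g)^B)$ for all $B$. On $P(\A)$ we have $\rho\geq\Delta/Y$. Write
\[
\EE\phi(g)=\sum_{\gamma\in Q(F)\backslash G(F)}\phi(\gamma g).
\]
The sum is indexed by the lines in $F^4$.

\medskip
\textbf{Lemma 2.2.}
\begin{enumerate}
\item[(a)] \emph{If $\gamma\neq\gamma'$ in $Q(F)\backslash G(F)$, then $\rho(\gamma g)\rho(\gamma'g)\geq1$ or $\tau(\gamma g)\leq\rho(\gamma'g)$.}
\item[(b)] \emph{The function $\Xi=\tau^3(1+\rho)^{-6}$ satisfies $\EE\,\Xi\ll1$ uniformly on $G(\A)$.}
\item[(c)] \emph{If $\gamma\neq\gamma'$ in $M_0(F)\backslash M(F)$, then $Y(\gamma p)Y(\gamma'p)\leq\Delta(p)$.}
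\end{enumerate}

\emph{Proof.} (a) If the two lines are not orthogonal, apply the product formula to their symplectic pairing. If they are orthogonal, the second line competes in the minimum defining $\tau(\gamma g)$.

(b) Let $\rho_0\ll1$ be the least value of $\rho(\gamma g)$. The number of $\gamma$ with $\rho(\gamma g)\leq R$ is $\ll1+(R/\rho_0)^2$. Indeed, $g$ defines a lattice in $F_\infty^4$ whose points are $\gg\rho_0^{1/2d}$ apart, and each such line contains a nonzero lattice point of length $\ll R^{1/2d}$. By (a), every $\gamma$ other than a fixed minimizer satisfies $\tau(\gamma g)/(1+\rho(\gamma g))\ll\rho_0$. Hence
\[
\EE\,\Xi(g)\ll1+\rho_0^3\sum_\gamma(1+\rho(\gamma g))^{-3}\ll1+\rho_0\ll1 .
\]

(c) We have $Y=|\det Z|^2/(|\nu|\,\|(0,1)Z\|^2)$. Also $\|xZ\|\,\|x'Z\|\geq|\det Z|$ for independent $x,x'\in F^2$. $\square$

\medskip
\textbf{Lemma 2.3.} \emph{There are absolute constants $c_1,c_2>0$ with the following property. Let $\Phi$ be a smooth function on $[G]$, invariant under the principal congruence subgroup of level $\mathfrak m$, whose archimedean derivatives of order at most $c_1d$ are bounded by $1$. Then for $X\geq1$,}
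\[
\int_{\PP_X}\Phi=\int_{[G]}\Phi+O_F\big((\N\mathfrak m)^{c_1}X^{-c_2}\big).
\]

\emph{Proof.} This is Margulis's thickening argument (see [KM]), arranged so that the exponents do not depend on $d$. Let $a$ be $m(1,X^{1/2d})$ at each real place, so that $\Delta(a)=1/X$. We first claim that
\begin{equation}\label{horo}
\int_{[N]}\Phi(na)\,dn=\int_{[\mathrm{Sp}_4]}\Phi+O\big((\N\mathfrak m)^{O(1)}X^{-c}\big)
\end{equation}
for an absolute $c>0$. By strong approximation, both integrals take place on $\Gamma\backslash\mathrm{Sp}_4(\R)^d$, with $\Gamma$ of level $\mathfrak m$. The first is over a torus of diameter $\ll(\N\mathfrak m)^{1/d}$.

Let $P^-$ be the opposite parabolic in $\mathrm{Sp}_4(\R)^d$. Conjugation $p\mapsto a^{-1}pa$ does not expand $P^-$. So $p\mapsto\Phi(npa)$ has bounded derivatives of order at most $d$ near $p=1$. Take a smooth signed measure on $P^-$ of mass one, supported within $\epsilon$ of the identity, whose moments of orders $1,\dots,d-1$ vanish; it is obtained by rescaling a fixed one in exponential coordinates. By Taylor's theorem, averaging over $p$ against it changes the left side of (\ref{horo}) by $O(\epsilon^d)$.

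Using a smooth partition of unity on the torus, we write the average as a matrix coefficient $\langle a\Phi,u\rangle$. Here $\int u=1$, and the derivatives of $u$ of order $O(d)$ are $\ll(\N\mathfrak m\,\epsilon^{-d})^{O(1)}$. No factor $\mathrm{Sp}_4(\R)$ fixes a nonzero vector orthogonal to the constants. For such representations of $\mathrm{Sp}_4(\R)$, matrix coefficients decay at a universal polynomial rate, at the cost of a bounded number of derivatives [Oh]. Applying this to each factor gives
\[
\langle a\Phi,u\rangle=\int_{[\mathrm{Sp}_4]}\Phi+O\big((\N\mathfrak m\,\epsilon^{-d})^{O(1)}X^{-c'}\big).
\]
Taking $\epsilon^d$ to be a small negative power of $X$ proves (\ref{horo}).

Let $M^1$ be the kernel of $\Delta$ in $M(\A)$. By reduction theory, each point of $M(F)\backslash M^1$ has a representative $m=t_yk$. Here $k$ lies in a fixed compact set, $y\geq1$, and $t_y$ is $m(\mathrm{diag}(y^{1/2d},y^{-1/2d}),1)$ at each real place. The points which need $y>y'$ have measure $O(1/y')$. Apply (\ref{horo}) to $\Phi(\cdot\,m)$, at a cost of $y^{O(1)}$, when $y$ is less than a small power of $X$. Use the trivial bound otherwise, and integrate over $m$. The main terms give $\int_{[G]}\Phi$, because $M^1$ realizes every similitude. $\square$

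\medskip
Locally or globally, let $\mathrm{Ind}(\pi,s)$ be the space of smooth $\pi$-valued functions with
\[
\phi(g_0g)=\rho(g_0)^{-1-s}\pi(h(g_0))\phi(g)\qquad(g_0\in Q).
\]
This is unitary for $\mathrm{Re}\,s=0$. We regard a global section as a function on $Q(F)\backslash G(\A)$ by evaluating cusp forms at the identity.

\medskip
\textbf{Lemma 2.4.} \emph{Let $\pi_1,\dots,\pi_r$ come from distinct newforms. Let $\phi_s\in\bigoplus_i\mathrm{Ind}(\pi_i,s)$ be an entire family of fixed level which, with all its derivatives on $\mathbf K$, decays rapidly in vertical strips. Then $\phi=\frac1{2\pi i}\int_{(2)}\phi_s\,ds$ satisfies}
\[
\int_{[G]}|\EE\phi|^2\leq2\int_{[G]}\EE(|\phi|^2).
\]

\emph{Proof.} By approximation and Fatou's lemma, we may assume that $\phi$ is $\mathbf K$-finite and compactly supported in $\rho$. Langlands's inner product formula [MW, II.2.1] expresses the left side as a constant times
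\[
\int_{(2)}\big(\langle\phi_s,\phi_{-\bar s}\rangle+\langle\mathcal M(s)\phi_s,\phi_{\bar s}\rangle\big)\,ds,
\]
where $\mathcal M(s)$ is the intertwining operator. The first term gives $\int\EE(|\phi|^2)$.

On $\mathrm{Ind}(\pi_i,s)$, the operator $\mathcal M(s)$ is $L^S(2s,\Ad\,\pi_i)/L^S(1+2s,\Ad\,\pi_i)$ times finitely many local operators. These converge for $\mathrm{Re}\,s>0$, since $\pi_i$ is tempered. So $\mathcal M(s)$ has no poles in $\mathrm{Re}\,s>0$. By the general theory [MW, IV.3] we may move the contour to $\mathrm{Re}\,s=0$, where $\mathcal M(s)$ is unitary. Cauchy-Schwarz then bounds the second term by the first. $\square$

\subsection{Local Fourier coefficients}

Identify $T=(a,b,c)$ with the form $ax^2+bxy+cy^2$. For $m=m(Z,\nu)$, let $T[m]$ be the form $\nu^{-1}T\circ Z$. Put
\[
\psi_T(n(U))=\psi(aU_{11}+bU_{12}+cU_{22}),
\]
so that $\psi_T(mnm^{-1})=\psi_{T[m]}(n)$. For $m_0\in M_0$, the first coefficient of $T[m_0]$ is $ay_1$. Both conjugation by $m_0$ on $N_0\backslash N$ and the substitution $T\mapsto T[m_0]$ on $(b,c)$ have modulus $|y_1|^{1/2}|y_2|^{3/2}$.

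A \emph{kernel} is a function $J(T,m)$, defined for $a$ invertible, such that
\[
J(T,m_0m)=J(T[m_0],m)\qquad(m_0\in M_0).
\]
We abbreviate $J(T,1)$ to $J(T)$. Realize $\pi_v$ in its Kirillov model. By the modulus just computed, a section $\phi\in\mathrm{Ind}(\pi_v,s)$ with $\mathrm{Re}\,s>0$ defines a kernel
\begin{equation}\label{kernel}
J(T,m)=|a|^s\Delta(m)^{s-\frac12}\int_{N_0\backslash N}\phi(nm)(a)\,\overline{\psi_T(n)}\,dn .
\end{equation}

\textbf{Lemma 2.5.} \emph{Let $v$ be any place. Let $J$ be a kernel whose restriction to $F_v^\times\times F_v^2\times\mathbf K_{M,v}$ is smooth and compactly supported. Then $J$ is the kernel of a section $\phi_s\in\mathrm{Ind}(\pi_v,s)$ which vanishes outside $QP$. These sections are entire in $s$, of fixed level, and of polynomial growth in vertical strips.}

\emph{Proof.} Define $\phi_s$ on $P$ by Fourier inversion of (\ref{kernel}) in $(b,c)$. This is allowed because the Kirillov model contains $C_c^\infty(F_v^\times)$. The result is $P_0$-equivariant, so it extends to the open cell $QP$. As a function of $(U_{12},U_{22})$ it is compactly supported if $v$ is finite, and Schwartz if $v$ is real. Since $\pi_v$ has moderate growth, its extension by zero is smooth. On $P$ it depends on $s$ only through $|a|^{-s}\Delta^{-s}$, which gives the last assertions. $\square$

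\medskip
Now let $v\nmid2$ be finite, with $\pi_v$ and $\psi_v$ unramified. Let $K_v$ be a quadratic \'etale algebra. An integral ideal $\mathfrak a$ of $K_v$ is \emph{primitive} if $\varpi\nmid\mathfrak a$. For such an ideal, let $T_{\mathfrak a}$ be the norm form of $\OO_{K_v}$ in a basis whose first vector generates $\mathfrak a$. Part (b) below is known in the unramified cases [BFF]. We include the computation because we also need part (a).

\medskip
\textbf{Lemma 2.6.} \emph{Let $J$ be the kernel of the normalized spherical section, with $\mathrm{Re}\,s>0$. Put $z=q^{-1/2-s}$, $\lambda=\lambda(v)$ and $j=\val a$.}
\begin{enumerate}
\item[(a)] \emph{$J(T)$ vanishes unless $T$ is integral. For integral $T$ we have $J(T)\ll(j+1)^3|z|^j$. If $j=0$, then $J(T)=1+O(|z|^2)$, and its mean over $c\in\OO_v$ is $1$. If $j=1$ and $b$ is a unit, then $J(T)=\lambda z$. The constants are absolute.}
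\item[(b)] \emph{For an unramified character $\chi$ of $K_v^\times/F_v^\times$,}
\[
\sum_{\mathfrak a\ \mathrm{primitive}}\chi(\mathfrak a)J(T_{\mathfrak a})=\frac{L_v(\frac12+s,f\otimes\theta_\chi)}{L_v(1+2s,\Ad\,\pi)} .
\]
\end{enumerate}

\emph{Proof.} The vanishing follows from invariance under $N(\OO_v)$, so let $T$ be integral. Write $\lambda_j$ for the Hecke eigenvalue at $\varpi^j$, with $\lambda_j=0$ for $j<0$. The spherical Kirillov vector is $|a|^{1/2}\lambda_{\val a}$.

Let $n$ have $(U_{11},U_{12},U_{22})=(0,x,y)$, and write $n=g_0k$ with $g_0\in Q$ and $k\in\mathbf K_v$. Then $\rho(n)=\max(1,|x|,|y|)^2$, and
\[
\OO_v^2\,h(g_0)^{-1}=\{(t_1,t_3):(t_1,\,t_2,\,t_3+t_2x,\,t_1x+t_2y)\in\OO_v^4\text{ for some }t_2\}.
\]
Put $(\xi,\vartheta)=(x,0)$ if $|y|\leq1$, and $(\xi,\vartheta)=(x/y,x^2/y)$ otherwise. Let $q^i=\max(1,|\xi|)$. The lattice above has basis $\varpi^i(1,\vartheta)$, $(0,\varpi^{-i})$. Hence
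\[
\phi(n)(a)=\rho(n)^{-1-s}\,\psi(-a\vartheta)\,|a|^{1/2}q^i\lambda_{j-2i}.
\]
Integrating, with $\xi$ as a variable in place of $x$, gives
\begin{equation}\label{explicit}
J(T)=z^j\sum_{0\leq i\leq j/2}z^{2i}\lambda_{j-2i}\int_{\max(1,|\xi|)=q^i}\big(\psi(-b\xi)+\mathcal G(T(\xi,1))\big)\,d\xi,
\end{equation}
where $\mathcal G(t)=\int_{|y|>1}|y|^{-1-2s}\psi(-yt)\,dy$. We have $\mathcal G(t)=0$ for $t\notin\OO_v$, and otherwise
\[
1+\mathcal G(t)=(1-z^2)\sum_{0\leq n\leq\val t}(qz^2)^n .
\]
The set where $\val T(\xi,1)\geq n$ has volume at most $2q^{(j-n)/2}$. So the integral in (\ref{explicit}) is $O((j+1)q^i)$, and the general bound follows.

Let $V_n$ be the volume of the part of that set lying in $\OO_v$. The term $i=0$ of (\ref{explicit}) equals
\[
z^j\lambda_j(1-z^2)\sum_{n\geq0}(qz^2)^nV_n .
\]
If $j=0$, then $V_n\leq2q^{-\lceil n/2\rceil}$, and the mean of $V_n$ over $c$ is $q^{-n}$. This gives the claims for $j=0$. If $j\geq1$ and $b$ is a unit, then $V_n=q^{-n}$. In that case $T(\xi,1)\notin\OO_v$ on the shells with $i\geq1$. The integral of $\psi(-b\xi)$ over such a shell is $-1$ for $i=1$ and $0$ for $i>1$. Thus
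\begin{equation}\label{split}
J(T)=z^j(\lambda_j-z^2\lambda_{j-2}),
\end{equation}
which completes (a).

For (b), let $\alpha^{\pm1}$ be the Satake parameters, so that
\[
L_v(1+2s,\Ad\,\pi)^{-1}=(1-\alpha^2z^2)(1-z^2)(1-\alpha^{-2}z^2).
\]
If $v$ is inert, the only term is $1-z^2$. If $v$ is ramified with prime $\mathfrak p$, the two terms sum to $1-z^4+\chi(\mathfrak p)\lambda z(1-z^2)$. Both agree with the claim. If $v$ is split, the unit ideal gives $1+z^2$, while $\mathfrak p^j$ and $\bar{\mathfrak p}^j$ give (\ref{split}). On the other side, the coefficient of $\chi(\mathfrak p)^{\pm j}$ in $L_v(\frac12+s,f\otimes\theta_\chi)$ is $z^j\sum_n\lambda_{j+n}\lambda_nz^{2n}$. Summing the geometric series, this is $L_v(1+2s,\Ad\,\pi)$ times $1+z^2$ for $j=0$, and times (\ref{split}) for $j\geq1$. $\square$

\section{Reduction to a variance estimate}

Let $f_i$ have representation $\pi_i$ and eigenvalues $\lambda_i$. Fix a finite set $S$ of finite places containing those above $2$, the different, the conductors, and the places defining $\KK$. We take $S$ so large that
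\[
\varepsilon_S=\sum_{v\notin S}q_v^{-2}
\]
is less than a small absolute constant. Until the end of the proof of Theorem 1.1, we assume that $\KK$ is defined by prescribing $K_v$ for every $v\in S$. The signs $(-1)^{e_i}$ are then constant on $\KK$. Let $\kappa_i$ be the residue of $L^S(s,\pi_i\times\pi_i)$ at $s=1$, and put $\LL=\log X$.

Let $\delta>0$ be a small absolute constant, to be chosen in section four. Fix real functions $\vartheta,l\in C_c^\infty(-\delta,\delta)$, with $\vartheta$ even of integral one, $l(0)=0$ and $l'(0)=-1$. Let $k_i^0$ be the convolution of $\vartheta$ with $(1-x)^{e_i}1_{x<1}$. Let $k_i$ be the product of $k_i^0$ with a fixed smooth cutoff which is $1$ for $x\geq-\frac12$ and $0$ for $x\leq-1$. Then $k_i$ is supported in $[-1,1+\delta]$, and $k_i(0)=1$. Write $\tilde k(\sigma)=\int k(x)e^{\sigma x}dx$.

Put $r_\chi(\mathfrak l)=\sum_{\mathfrak a\bar{\mathfrak a}=\mathfrak l}\chi(\mathfrak a)$. Our mollifier is
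\[
M_i(\chi)=\sum_{\mathfrak l}c_i(\mathfrak l)r_\chi(\mathfrak l),\qquad
c_i(\mathfrak l)=\frac{\mu(\mathfrak l)\lambda_i(\mathfrak l)}{\sqrt{\N\mathfrak l}}\,l\Big(\frac{\log\N\mathfrak l}{\LL}\Big),
\]
where $\mathfrak l$ runs over the ideals of $\OO_F$ prime to $S$. Call a function $R$ \emph{admissible} if it is entire, real on $\R$, and of rapid decay in vertical strips. For such $R$, define a function of $(K,\chi)$ by
\[
W_i[R]=\kappa_i\LL\,M_i(\chi)\,\frac1{2\pi i}\int_{(1)}\tilde k_i(\sigma)R(\sigma/\LL)\,
\frac{L^S(\frac12+\sigma/\LL,f_i\otimes\theta_\chi)}{L^S(1+2\sigma/\LL,\Ad\,\pi_i)}\,d\sigma .
\]

In Lemma 4.1 we construct a nonzero continuous function $w\geq0$, supported in $[1,2]$ and depending only on $F$. Let $\langle\cdot\rangle_X$ be the mean over $K\in\KK$ with weights $w(D_K/X)$. Let $\avg$ be the mean over $\CC(K)$. The following estimate is proved in section four.

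\medskip
\textbf{Proposition 3.1.} \emph{Let $R_1,\dots,R_r$ be admissible, with a common value $R_i(0)=c_0\in\{0,1\}$. Put $W=\frac1r\sum_iW_i[R_i]$. Then, with absolute implied constants,}
\begin{align}
\limsup_{X\to\infty}\big\langle\avg|W-c_0|^2\big\rangle_X&\ll c_0\,(r^{-1}+\varepsilon_S),\label{var}\\
\limsup_{X\to\infty}\big\langle|\avg W-c_0|^2\big\rangle_X&\ll c_0\,\varepsilon_S.\label{mean}
\end{align}
\emph{When $c_0=0$, the convergence is uniform if $R_i(s)$ is replaced by $e^{ts}R_i(s)$ with $t$ in a bounded real interval.}

\medskip
\emph{Proof of Theorem 1.1.} Let $\gamma_i$ be the gamma factor of $f_i$. We take $c_0=1$ and
\[
R_i(s)=\frac{e^{s^2}L^S(1+2s,\Ad\,\pi_i)}{\gamma_i(-s)\,L^S(1,\Ad\,\pi_i)} .
\]
We first show that an extra zero makes $W_i[R_i]$ negligible. Abbreviate $L(s,f_i\otimes\theta_\chi)$ to $L(s)$, and consider
\[
\Lambda^*(s)=Q_K^s\,\frac{e^{s^2}}{\gamma_i(-s)}\,\frac{L_S(\frac12)}{L_S(\frac12-s)}\,L^S(\tfrac12+s).
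\]
This function is entire. It is the completed L-function times an even function which is finite and nonzero at $0$. If there is an extra zero, then $\tilde\vartheta(\sigma)\sigma^{-1-e_i}\Lambda^*(\sigma/\LL)$ is entire and odd. Its integral over $\mathrm{Re}\,\sigma=1$ therefore vanishes.

Now $\tilde k_i^0(\sigma)=e^\sigma\tilde\vartheta(\sigma)\sigma^{-1-e_i}$. For $X\leq D_K\leq2X$ we also have
\[
(Q_K/X)^s\,\frac{L_S(\frac12)}{L_S(\frac12-s)}=\sum_jp_je^{t_js},\qquad\sum_jp_j=1 .
\]
Here the number of terms, the $p_j$ and the $t_j$ are bounded independently of $X$, $K$ and $\chi$; say $|t_j|\leq t_0$. The difference $k_i^0-k_i$ is supported in $x\leq-\frac12$. Moving the contour to $\mathrm{Re}\,\sigma=20\LL$ shows that it contributes $O(X^{-9})$. So an extra zero gives $\sum_jp_jW_i[e^{t_js}R_i]\ll X^{-1}$, and hence
\[
|W_i[R_i]|\ll X^{-1}+\int_{-t_0}^{t_0}\big|W_i[se^{ts}R_i]\big|\,dt .
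\]
The right side tends to zero in mean square, by Proposition 3.1 with $r=1$ and $c_0=0$.

Let $W^*$ be $0$ where all $r$ functions have an extra zero, and $W$ elsewhere. We have shown that $W-W^*$ tends to zero in mean square. So $W^*$ also satisfies (\ref{var}) and (\ref{mean}). For each $K$, Cauchy-Schwarz gives $|\avg W^*|^2\leq(1-\beta)\avg|W^*|^2$. If $|\avg W^*-1|\leq\frac12$, it follows that
\[
\frac\beta{1-\beta}\leq\frac{\avg|W^*|^2-|\avg W^*|^2}{|\avg W^*|^2}\leq4\avg|W^*-1|^2 .
\]
The remaining fields have total weight $O(\varepsilon_S)+o(1)$, by (\ref{mean}). Thus
\[
\limsup_{X\to\infty}\Big\langle\min\Big(\frac\beta{1-\beta},B\Big)\Big\rangle_X\ll\frac1r+(1+B)\varepsilon_S
\]
with an absolute constant.

The function $D\mapsto\int_0^Xw(D/x)\frac{dx}x\big/\int_0^\infty w(x)\frac{dx}x$ lies between $1_{D\leq X}$ and $1_{D\leq2X}$. So the same bound holds for $\Av_\KK$, with twice the constant. A general family is a finite disjoint union of families of the kind just treated, and the bound passes to the union. Finally, let $S$ grow. $\square$

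\medskip
\emph{Proof of Corollary 1.2.} The form $f$ has $[E:E_0]$ conjugates under $\mathrm{Aut}(\C/\Q^{\mathrm{ab}})$, and this group fixes every $\chi$. By Lemma 2.1(a), these conjugates have their extra zeros at the same $\chi$. Apply Theorem 1.1 to them. $\square$

\medskip
\emph{Proof of Corollary 1.3.} Let $\beta_\iota$ be the proportion of extra zeros for $f^\iota$. Lemma 2.1(b) gives
\[
\rank A(H_K)\geq|\CC(K)|\sum_\iota(1-\beta_\iota).
\]
Summing the bound of Corollary 1.2 over $\iota$ proves (i). Applying Theorem 1.1 to all the $f^\iota$ proves (ii). Applying it to $f$ alone, with $B=1/(2t)$, proves the first claim of (iii).

It remains to bound the rank from above. The field $H'=H_K(A[2])$ has degree $\ll|\CC(K)|$, and its root discriminant is $\ll D_K$. By $2$-descent and Minkowski's bound for the class number,
\[
\rank A(H')\ll[H':\Q]+\log|\mathrm{Cl}(H')|\ll|\CC(K)|\log(2D_K).
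\]
The Brauer-Siegel theorem now gives the last claim. $\square$

\section{Klingen Eisenstein series on an expanding horosphere}

We now prove Proposition 3.1. Throughout, $X$ is large.

\subsection{Parseval's identity}

We first define a kernel $I=\bigotimes_vI_v$, which will represent the constant function $1$. Fix a nonzero smooth function $\omega\geq0$, with compact support in the set of positive definite real forms with $1\leq|b^2-4ac|\leq2^{1/d}$.
\begin{itemize}
\item For real $v$, put $I_v(T,m)=\omega(T[m])$.
\item For finite $v$, let $I_v$ be right $M(\OO_v)$-invariant, with $I_v(T)$ the indicator function of the integral forms with $a\in\OO_v^\times$.
\item For $v\in S$, require in addition that $T$ be $M(\OO_v)$-equivalent to the norm form of the prescribed $\OO_{K_v}$.
\end{itemize}

Let $\phi_{i,s}\in\mathrm{Ind}(\pi_i,s)$ be the product of the spherical sections at the finite $v\notin S$, and of the sections with kernel $I_v$ given by Lemma 2.5 at the other places. Let $J_{i,s}$ be the product of the local kernels. It converges for $\mathrm{Re}\,s>0$, by Lemma 2.6(a).

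For $v\notin S$, define
\[
\mathsf T_v\phi(g)=\int_{N(\OO_v)}\sum_Z\phi(g\,n\,m(Z,\varpi))\,dn,
\]
where $Z\OO_v^2$ runs over the $q+1$ sublattices of index $q$. On kernels, $\mathsf T_vJ(T)$ vanishes unless $T$ is integral, and then
\begin{equation}\label{hecke}
\mathsf T_vJ(T)=J(a/\varpi,\,b,\,\varpi c)+\sum_{x\bmod\varpi}J\big(\varpi a,\,b+2ax,\,T(x,1)/\varpi\big).
\end{equation}
Put $\mathsf M_i=\kappa_i\LL\sum_{\mathfrak l}c_i(\mathfrak l)\prod_{v\mid\mathfrak l}\mathsf T_v$. For $k\in C_c^\infty(\R)$, let
\begin{align*}
\phi_i[k]&=\mathsf M_i\,\frac1{2\pi i}\int_{(1)}\tilde k(\sigma)e^{-\sigma}R_i(\sigma/\LL)\,\phi_{i,\sigma/\LL}\,d\sigma,\\
J_i[k]&=\mathsf M_i\,\frac1{2\pi i}\int_{(1)}\tilde k(\sigma)R_i(\sigma/\LL)\,J_{i,\sigma/\LL}\,d\sigma .
\end{align*}
Move the contours far to the right, where everything converges absolutely. The Whittaker expansion and (\ref{kernel}) then show that $\phi=\phi_i[k]$ and $J=J_i[k]$ are related by
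\begin{equation}\label{inv}
\phi(nm)=X^{-1/2}\sum_{a\in F^\times}\int_{\A^2}J(T,m)\psi_T(n)\,db\,dc\qquad(\Delta(m)=1/X).
\end{equation}
The real components of our sections vanish outside $QP$. So on $\PP_X$,
\[
\EE\phi(p)=\sum_{\gamma\in P_0(F)\backslash P(F)}\phi(\gamma p).
\]
For $J=I$ we use the last two formulas to define $\phi_I$ and $\EE\phi_I$. Below, $(\phi,J)$ denotes any linear combination of these pairs.

If $a\in F^\times$ and $I(T,m)\neq0$, then $y_0\leq Y(m)\leq y_0^{-1}$ for a fixed $y_0>0$. Let $\mathscr Z\subset\PP_X$ be the set of points which have a representative with $Y\geq y_0$. Such a point has height at least $y_0X^{1/2}$ in $[\mathrm{PGL}_2]$. So $\mathscr Z$ has measure $O(X^{-1/2})$.

\medskip
\textbf{Lemma 4.1.} \emph{There is a function $w$ as in section three such that $\phi=\frac1r\sum_i\phi_i[k_i]-c_0\phi_I$ satisfies}
\begin{align*}
\frac1X\sum_{K\in\KK}w(D_K/X)\avg|W-c_0|^2&\leq\int_{\PP_X}|\EE\phi|^2,\\
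\frac1X\sum_{K\in\KK}w(D_K/X)\,|\avg W-c_0|^2&\leq\int_{\mathscr Z}|\EE\phi|^2 .
\end{align*}
\emph{Moreover, with $\mathfrak f$ running over the ideals prime to $S$,}
\[
\int_{\PP_X}|\EE\phi_I|^2=\frac1X\sum_{K\in\KK}\sum_{\mathfrak f}w(D_K\N\mathfrak f^2/X).
\]

\emph{Proof.} By unfolding, the $T$-th Fourier coefficient of $n\mapsto\EE\phi(nm)$ is
\[
X^{-1/2}\sum_{\gamma\in M_0(F)\backslash M(F)}J(T[\gamma^{-1}],\gamma m),
\]
where terms with vanishing first coefficient are omitted. It is zero unless $T$ is definite at every real place. Such a $T$ is $M(F)$-equivalent to the norm form $T_K$ of a unique CM extension $K$, written in a basis whose first vector is $1$.

Embed $K^\times/F^\times$ in $M(F)$ by $x\mapsto m(Z_x,x\bar x)$, where $Z_x$ is multiplication by $x$. The image has index two in the stabilizer of $T_K$. It is also a set of representatives for $M_0(F)\backslash M(F)$. So Parseval's identity gives
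\begin{equation}\label{pars}
\int_{\PP_X}|\EE\phi|^2=\frac{c_F}X\sum_K\int\Big|\sum_{\gamma\in K^\times/F^\times}J(T_K,\gamma m)\Big|^2dm .
\end{equation}
The integral is over $m\in(K^\times/F^\times)\backslash M(\A)$ with $\Delta(m)=1/X$. Each $M(\OO_v)$ has volume one, and $c_F>0$ depends only on $F$.

Let $K\in\KK$. Choose a finite adelic $m_K=m(Z,1)$ with $Z\widehat\OO_F^2=\widehat\OO_K$. For a finite idele $x$ of $K$, the coset $xm_KM(\widehat\OO_F)$ determines, and is determined by, the primitive integral ideal $\mathfrak a$ which equals $x^{-1}\OO_K$ up to an ideal of $F$. Write $J(\mathfrak a)$ for the value of the finite part of $J(T_K,\cdot)$ on this coset. Locally this is the value at $T_{\mathfrak a}$.

Put $\widehat J(\chi)=\sum_{\mathfrak a}\chi(\mathfrak a)J(\mathfrak a)$. Then $\widehat I=1$. The sublattices of index $q$ in $\OO_{K_v}$ on which the norm is divisible by $\varpi$ are the primes of relative degree one. So $\mathsf T_v$ multiplies $\widehat J$ by $r_\chi(v)$. With Lemma 2.6(b), this gives $\widehat{J_i[k_i]}=W_i[R_i]$. For the $\phi$ in the statement, we conclude that $\widehat J=W-c_0$.

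On each of these cosets, the condition $\Delta(m)=1/X$ reads
\[
\prod_{v\mid\infty}|\mathrm{disc}\,T_K[m_v]|=D_K/X,
\]
by the product formula. Define $w(D_K/X)$ to be $c_F$ times the integral of $\prod_{v\mid\infty}\omega(T_K[m_v])^2$ over this slice. All definite real forms are $M(\R)$-equivalent, so $w$ is a fixed function, and it has the required properties.

By Lemma 2.2(c), at most one term of $\sum_\gamma I(T_K,\gamma m)$ is nonzero. In particular, $K^\times/F^\times$ acts freely on our cosets when $w(D_K/X)\neq0$. Its orbits correspond to the classes $\mathfrak c$ in the group dual to $\CC(K)$. So these cosets contribute to (\ref{pars}) exactly
\[
\frac{w(D_K/X)}X\sum_{\mathfrak c}\Big|\sum_{\mathfrak a\in\mathfrak c}J(\mathfrak a)\Big|^2=\frac{w(D_K/X)}X\avg|\widehat J(\chi)|^2 .
\]
Discarding all other cosets and fields proves the first inequality. The term of the trivial class is $|\avg\widehat J|^2$. It comes from points where $I(T_K,m)\neq0$, and these lie in $\mathscr Z$. This proves the second inequality.

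Finally, take $J=I$. The integral in (\ref{pars}) unfolds to $\int I(T_K,m)^2dm$. A finite coset in the support corresponds to a lattice in $K$ which contains $1$ as a primitive vector and on which the norm is integral. Such a lattice is an order. The conditions at $S$ say that $K\in\KK$ and that the conductor $\mathfrak f$ is prime to $S$. The discriminant of this order has norm $D_K\N\mathfrak f^2$, which gives the last formula. $\square$

\subsection{Passing to the diagonal}

For a suitable constant $c_F'>0$, define
\[
\|J\|^2=c_F'\int_{\A^\times\times\A^2\times\mathbf K_M}|J(T,k)|^2\,d^\times a\,db\,dc\,dk .
\]
We claim that
\begin{equation}\label{diag}
\int_{\PP_X}\EE(|\phi|^2)=\|J\|^2,\qquad\int_{\PP_X}\EE(1_{Y\geq y_0}|\phi|^2)=\|1_{|a|\geq y_0}J\|^2 .
\end{equation}
To see this, unfold to $P_0(F)\backslash P(\A)$ and apply Plancherel's formula to (\ref{inv}) on $N_0(F)\backslash N(\A)$. This gives $|y_1y_2|\sum_a\int|J(T,m)|^2\,db\,dc$, where $m=m_0k$. Replacing $T$ by $T[m_0]$ introduces the factor $|y_1|^{-1/2}|y_2|^{-3/2}$. The Haar measure of $M$ introduces $|y_2/y_1|^{1/2}$. These three factors have product one.

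The diagonal torus has coordinates $y_1$ and $\det Z/\nu$. The second has fixed norm, so it ranges over a compact set modulo $F^\times$. The first combines with the sum over $a\in F^\times$ to give an integral over $\A^\times$. This proves (\ref{diag}).

Use a fixed partition of unity to write $k_i=k_i^\flat+k_i^\sharp$, with supports in $[-1,1-4\delta]$ and $[1-5\delta,1+\delta]$ respectively. Put
\[
\phi^\flat=\frac1r\sum_i\phi_i[k_i^\flat]-c_0\phi_I,\qquad\phi^\sharp=\frac1r\sum_i\phi_i[k_i^\sharp],
\]
and let $J^\flat,J^\sharp$ be their kernels.

\medskip
\textbf{Lemma 4.2.} \emph{If the absolute constant $\delta$ is small enough, then as $X\to\infty$,}
\begin{align*}
\int_{\PP_X}|\EE\phi^\flat|^2&=\|J^\flat\|^2+o(1),&\int_{\mathscr Z}|\EE\phi^\flat|^2&\leq\|1_{|a|\geq y_0}J^\flat\|^2+o(1),\\
\int_{\PP_X}|\EE\phi^\sharp|^2&\leq2\|J^\sharp\|^2+o(1),&\int_{\mathscr Z}|\EE\phi^\sharp|^2&=o(1).
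\end{align*}
\emph{Also $\int_{\PP_X}|\EE\phi_I|^2=\|I\|^2+o(1)$.}

\emph{Proof.} We begin with pointwise bounds. By the rapid decay of cusp forms, $\phi_{i,s}\ll_B\rho^{-1-\mathrm{Re}\,s}\tau^B$, with polynomial dependence on $s$ in vertical strips. Suppose $k$ is supported in $[\alpha,\alpha']$. In the integral defining $\phi_i[k]$, move $s=\sigma/\LL$ to the line $\mathrm{Re}\,s=-1$ or to the line $\mathrm{Re}\,s=B-1$.

The operator $\mathsf M_i$ is a combination of right translations with total mass $O(X^{2\delta}/\LL)$. A translation occurring in $\mathsf T_v$ is by an integral matrix of similitude $\varpi$, so it changes $\rho$ and $\tau$ by a factor at most $q$. Therefore
\begin{equation}\label{size}
\phi_i[k]\ll_BX^{1-\alpha+2\delta}\,(1+X^{1-\alpha'-\delta}\rho)^{-B}\min(1,X^\delta\tau)^B .
\end{equation}
The same bound holds for every archimedean derivative. It also holds with absolute values inside the sum over $\mathfrak l$.

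For $\phi_I$, write $p=m_0\,n(U)\,k$ with $k\in\mathbf K_M$, and put $\Theta=\|(1,U_{12},U_{22})\|$. By (\ref{inv}), $\phi_I(p)$ vanishes unless $|y_1|\asymp1$. In that case it is $|y_2|^{-1}$ times a sum of boundedly many Fourier transforms of smooth compactly supported functions. So $\phi_I(p)\ll_BX\Theta^{-B}$. Since $\rho(p)\asymp\Theta^2/X$ and $\tau(p)\gg\Theta^{-2}$, the function $\phi_I$ satisfies (\ref{size}) with $\alpha=\alpha'=0$.

\emph{The short part.} By (\ref{size}), we always have $\phi^\flat\ll X^3$, and we have $\phi^\flat\ll X^{-10}\,\Xi$ unless
\begin{equation}\label{exc}
\rho<X^{-2\delta}<\tau .
\end{equation}
By Lemma 2.2(a), at most one of the points $\gamma p$ satisfies (\ref{exc}). By Lemma 2.2(b), the others contribute $O(X^{-10})$ in total. Thus
\[
|\EE\phi^\flat|^2=\EE(|\phi^\flat|^2)+O(X^{-7})
\]
on $\PP_X$, and the same holds for $\phi_I$. Now apply (\ref{diag}).

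If $\gamma p$ satisfies (\ref{exc}), then $Y(\gamma p)\geq\Delta(p)/\rho(\gamma p)>X^{2\delta-1}$. For $p\in\mathscr Z$, Lemma 2.2(c) then forces $Y(\gamma p)\geq y_0$. So the second formula in (\ref{diag}) gives the bound over $\mathscr Z$.

\emph{The long part.} By (\ref{size}), $\phi^\sharp$ and its derivatives are $O(X^{22\delta}\,\Xi)$. Hence $|\EE\phi^\sharp|^2$ and $\EE(|\phi^\sharp|^2)$ are $O(X^{44\delta})$ on all of $[G]$, together with their derivatives. The integral over $\mathscr Z$ is therefore $O(X^{44\delta-1/2})$.

Expand both functions as double sums over $\mathfrak l,\mathfrak l'$. Each term has level of norm $\ll\N(\mathfrak l\mathfrak l')\leq X^{2\delta}$. By Lemma 2.3, for each of the two functions, the integrals over $\PP_X$ and over $[G]$ differ by $O(X^{(44+2c_1)\delta-c_2})$. Choose $\delta$ so that both of these exponents are negative. Lemma 2.4 then gives
\[
\int_{\PP_X}|\EE\phi^\sharp|^2\leq2\int_{[G]}\EE(|\phi^\sharp|^2)+o(1)=2\int_{\PP_X}\EE(|\phi^\sharp|^2)+o(1),
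\]
and (\ref{diag}) finishes the proof. $\square$

\medskip
The last formula of Lemma 4.1 and the count of fields in $\KK$ now give
\begin{equation}\label{mass}
\lim_{X\to\infty}\frac1X\sum_{K\in\KK}w(D_K/X)=\frac{\|I\|^2}{\zeta_F^S(2)}\geq\tfrac12\|I\|^2 .
\end{equation}

\subsection{The diagonal terms}

It remains to compute inner products of kernels. We normalize them so that $\langle I,I\rangle=1$.

\medskip
\textbf{Lemma 4.3.} \emph{Let $k,k^*$ be among the functions $k_i^\flat,k_i^\sharp$. Then, with absolute constants in the $O$-terms,}
\begin{align*}
\langle J_i[k],I\rangle&=c_0\big(k(0)+O(\varepsilon_S)\big)+o(1),\\
\langle J_i[k],J_j[k^*]\rangle&=c_0\big(k(0)k^*(0)+O(1_{i=j}+\varepsilon_S)\big)+o(1).
\end{align*}
\emph{If the second integral is restricted to those $a$ which are units outside a fixed finite set of places, then the term $1_{i=j}$ may be dropped.}

\emph{Proof.} Apply Laplace inversion to $l$, and put $s=\sigma/\LL$ and $u=\xi/\LL$. Then
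\[
J_i[k]=\frac{\kappa_i\LL}{(2\pi i)^2}\int_{(1)}\int_{(1)}\tilde k(\sigma)\,\tilde l(\xi)\,R_i(s)\prod_{v\in S\text{ or }v\mid\infty}I_v\ \prod_{v\notin S}U_v\;d\sigma\,d\xi,
\]
where
\[
U_v=\big(1-\lambda_i(v)q^{-1/2-u}\,\mathsf T_v\big)J_{i,s,v}.
\]
Write $\lambda=\lambda_i(v)$. Lemma 2.6(a) and (\ref{hecke}) give the following for integral $T$.
\begin{itemize}
\item If $\val a=0$, at most two terms of (\ref{hecke}) are nonzero, so $U_v=1+O(q^{-1})$. The mean of $\mathsf T_vJ_{i,s,v}$ over $(b,c)$ equals the mean of $J_{i,s,v}(\varpi a,b,c)$, which is $\lambda q^{-1/2-s}+O(q^{-3/2})$. So the mean of $U_v$ is $1-\lambda^2q^{-1-s-u}+O(q^{-2})$.
\item If $\val a=1$ and $b$ is a unit, one value of $x$ contributes to (\ref{hecke}), and $U_v=\lambda q^{-1/2}(q^{-s}-q^{-u})+O(q^{-3/2})$.
\item If $\val a=n\geq1$, then in all cases $U_v\ll(n+2)^3q^{-n/2}$.
\end{itemize}
In the first case the error is in fact $O(q^{-1-2/\LL})$. So for fixed $X$ the product converges absolutely and may be integrated place by place.

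All our kernels $J_i[k]$ are real. Using stars for the variables belonging to $J_j[k^*]$, we find
\begin{multline*}
\int U_vU_v^*=1-\lambda^2q^{-1-s-u}-\lambda^{*2}q^{-1-s^*-u^*}\\
+\lambda\lambda^*q^{-1}(q^{-s}-q^{-u})(q^{-s^*}-q^{-u^*})+O(q^{-2}).
\end{multline*}
Put $L_{ij}(s)=L^S(1+s,\pi_i\times\pi_j)$. Its factor at $v$ is $1+\lambda\lambda^*q^{-1-s}+O(q^{-2})$. So the product of the local integrals is $(1+O(\varepsilon_S))\,Z_{ij}$, where
\[
Z_{ij}=\frac1{L_{ii}(s+u)L_{jj}(s^*+u^*)}\cdot\frac{L_{ij}(s+s^*)L_{ij}(u+u^*)}{L_{ij}(s+u^*)L_{ij}(u+s^*)} .
\]
For $i\neq j$, the second quotient tends to $1$ as $X\to\infty$, because $L_{ij}$ is finite and nonzero at $0$. For $i=j$ we use $L_{ii}(s)\sim\kappa_i/s$. Altogether,
\[
\kappa_i\kappa_j\LL^2Z_{ij}\longrightarrow(\sigma+\xi)(\sigma^*+\xi^*)+1_{i=j}\,\frac{(\sigma^2-\xi^2)(\sigma^{*2}-\xi^{*2})}{(\sigma+\sigma^*)(\xi+\xi^*)} .
\]

For $\mathrm{Re}\,\sigma=2$, Mertens's estimate gives
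\[
|\log L_{ij}(\sigma/\LL)-\log L_{ij}(1/\LL)|\ll1+\sum_v\frac{|q^{-\sigma/\LL}-q^{-1/\LL}|}q\ll\log(2+|\sigma|).
\]
So $\LL^2Z_{ij}$ is bounded by a fixed polynomial in the four variables. The transforms $\tilde k$ and $\tilde l$ decay rapidly, and $R_i(s)$ tends boundedly to $c_0$. Dominated convergence therefore applies. We have
\[
\frac1{(2\pi i)^2}\int_{(1)}\int_{(1)}\tilde k(\sigma)\,\tilde l(\xi)\,(\sigma+\xi)\,d\sigma\,d\xi=-k'(0)l(0)-k(0)l'(0)=k(0).
\]
This gives the main term of the second formula. The other terms are $O(c_0(1_{i=j}+\varepsilon_S))$. The constant is absolute, because $k$, $k^*$ and $l$ come from a finite list depending only on $\delta$.

For the first formula, the local integral is the mean of $U_v$ over $\val a=0$. The product of these means is $(1+O(\varepsilon_S))/L_{ii}(s+u)$, and we conclude in the same way.

For the restricted integral, the term involving $\lambda\lambda^*$ is absent at all but finitely many places. At each remaining place it is bounded and tends to zero. So the second quotient in $Z_{ij}$ is replaced by a bounded factor tending to $1$, even when $i=j$. $\square$

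\medskip
\emph{Proof of Proposition 3.1.} We have $k_i^\flat(0)=1$ and $k_i^\sharp(0)=0$. Expand the squares and apply Lemma 4.3. The main terms cancel, and only $r$ of the $r^2$ pairs have $i=j$. Hence
\[
\limsup_{X\to\infty}\frac{\|J^\flat\|^2+\|J^\sharp\|^2}{\|I\|^2}\ll c_0\Big(\frac1r+\varepsilon_S\Big).
\]
On the support of $J^\flat$, the idele $a$ is integral, and its real components are bounded. So $|a|\geq y_0$ forces $a$ to be a unit outside a fixed finite set of places. The last part of Lemma 4.3 therefore gives
\[
\limsup_{X\to\infty}\frac{\|1_{|a|\geq y_0}J^\flat\|^2}{\|I\|^2}\ll c_0\,\varepsilon_S .
\]
Now apply Lemma 4.1 to $\phi=\phi^\flat+\phi^\sharp$, followed by Lemma 4.2 and (\ref{mass}). This proves (\ref{var}) and (\ref{mean}).

The errors in Lemma 4.2 depend on $R_i$ only through its bounds in vertical strips. When $c_0=0$, we also have $e^{ts}R_i(s)\ll|\sigma|/\LL$ on our contours, uniformly for bounded $t$. This gives the uniformity asserted in the proposition. $\square$

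\section*{References}

\begingroup
\setlength{\parindent}{0pt}\setlength{\parskip}{4pt}

[BLGGT] T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179

[Bl] D. Blasius, \emph{Hilbert modular forms and the Ramanujan conjecture}, in Noncommutative Geometry and Number Theory, Vieweg

[Bo] S. B\"ocherer, \emph{\"Uber gewisse Siegelsche Modulformen zweiten Grades}, Math. Ann. 261

[BFF] D. Bump, S. Friedberg and M. Furusawa, \emph{Explicit formulas for the Waldspurger and Bessel models}, Israel J. Math. 102

[BT] A. Burungale and Y. Tian, \emph{Horizontal non-vanishing of Heegner points and toric periods}, Adv. Math. 362

[Ch] G. Chinta, \emph{Analytic ranks of elliptic curves over cyclotomic fields}, J. Reine Angew. Math. 544

[CC] D. Choi and Y. Choie, \emph{Non vanishing of central values of modular L-functions for Hecke eigenforms of level one}, arXiv:1001.5181

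[CV] C. Cornut and V. Vatsal, \emph{Nontriviality of Rankin-Selberg L-functions and CM points}, in L-functions and Galois Representations, Cambridge

[DW] B. Datskovsky and D. Wright, \emph{Density of discriminants of cubic extensions}, J. Reine Angew. Math. 386

[FI] E. Fouvry and H. Iwaniec, \emph{Low-lying zeros of dihedral L-functions}, Duke Math. J. 116

[GJ] S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$}, Ann. Sci. \'Ecole Norm. Sup. 11

[GT] B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. 171

[Ha] D. Hansen, \emph{Mordell-Weil growth for GL2-type abelian varieties over Hilbert class fields of CM fields}, arXiv preprint, 2010

[HY] P. Humphries and L. Yang, \emph{Rankin-Selberg subconvexity via spectral reciprocity}, arXiv:2606.11451

[KM] D. Kleinbock and G. Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. 171

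[KMV] E. Kowalski, P. Michel and J. VanderKam, \emph{Non-vanishing of high derivatives of automorphic L-functions at the center of the critical strip}, J. Reine Angew. Math. 526

[MV] P. Michel and A. Venkatesh, \emph{Heegner points and non-vanishing of Rankin/Selberg L-functions}, Clay Math. Proc. 7

[MW] C. Moeglin and J.-L. Waldspurger, \emph{Spectral Decomposition and Eisenstein Series}, Cambridge Tracts in Math. 113

[MB] L. Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem II}, Ann. Sci. \'Ecole Norm. Sup. 22

[Oh] H. Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. 113

[Ro] D. Rohrlich, \emph{On L-functions of elliptic curves and cyclotomic towers}, Invent. Math. 75

[Te1] N. Templier, \emph{A nonsplit sum of coefficients of modular forms}, Duke Math. J. 157

[Te2] N. Templier, \emph{Minoration du rang des courbes elliptiques sur les corps de classes de Hilbert}, Compositio Math. 147

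[Wo] M. Wood, \emph{On the probabilities of local behaviors in abelian field extensions}, Compositio Math. 146

[YZZ] X. Yuan, S. Zhang and W. Zhang, \emph{The Gross-Zagier Formula on Shimura Curves}, Ann. of Math. Studies 184

\endgroup
\end{document}
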